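\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathfrak A}
\newcommand{\bB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Feas}{Feas}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\blp}{blp}
\DeclareMathOperator{\lex}{lex}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{A Dichotomy for Constant-Query Testing of\\ Valued Constraint Satisfaction Problems}
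\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which finite-domain constraint satisfaction problems (CSPs), and more generally which \emph{valued} CSPs, can be tested with a constant number of queries in the bounded-degree model. They are the problems whose template has symmetric fractional polymorphisms of all arities. Every other problem requires $\Omega(\sqrt n)$ queries. For CSPs, this closes a gap left by a theorem of Yoshida from 2011. The main step is to show that the basic linear programming relaxation is \emph{robust} whenever it is exact. For CSPs we obtain the loss $O(1/\log(1/\eps))$, which is best possible in general, by passing through a temporal CSP. For valued CSPs we use a distributivity theorem for finite idempotent commutative algebras.
\end{abstract}

\section{Introduction}

A \emph{constraint satisfaction problem (CSP)} asks whether values can be assigned to variables so that a list of constraints holds. The permitted constraints are given by a finite structure, the \emph{template}. In a \emph{valued} CSP (VCSP), constraints have costs, possibly infinite, and the question is whether the total cost can be kept within a threshold. A \emph{tester} for such a problem inspects a small part of the instance. It must distinguish positive instances from those that remain negative after any small fraction of the constraints is deleted. We work in the bounded-degree model of Goldreich and Ron~\cite{GR} and ask for which templates the number of queries can be independent of the number $n$ of variables.

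It has long been known that testing $2$-colourability takes $\Omega(\sqrt n)$ queries~\cite{GR} and that testing $3$-colourability takes $\Omega(n)$~\cite{BOT}. Yoshida~\cite[Theorem~1.4]{Y11} connected the general question to the \emph{basic linear programming relaxation (BLP)}. If BLP accepts an unsatisfiable instance, then $\Omega(\sqrt n)$ queries are needed. If BLP is \emph{robust}, meaning that every instance it almost accepts is almost satisfiable, then constantly many queries suffice. This leaves out the templates for which BLP is exact but not robust, if there are any.

Kun, O'Donnell, Tamaki, Yoshida, and Zhou~\cite{KOTYZ}, and independently Dalmau and Krokhin~\cite{DK}, proved robustness for the templates of \emph{width~1}, which are those solved by arc consistency. It was also claimed in~\cite{KOTYZ} that BLP is exact only for these templates, and this would have closed the gap. However, that claim is false (see~\cite[Example~99]{KS} and the account in~\cite{DKM}). To our knowledge, the classification has remained open since then.

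We complete the classification, and we do so for all finite-domain VCSPs. We prove that \emph{BLP is robust whenever it is exact}. It follows that a VCSP is testable with constantly many queries if its template has symmetric fractional polymorphisms of all arities, and that it requires $\Omega(\sqrt n)$ queries otherwise (Theorem~\ref{thm:main}).

The difficulty is that symmetric polymorphisms round only exact solutions of the relaxation, and nothing forces this rounding to be continuous. Our strategy is to repair an approximate solution before rounding it. We borrow a tie-breaking device from the classification of temporal VCSPs by Bodirsky, Bonnet, and Semani\v{s}inov\'a~\cite{BBS}, which our proof resembles in two respects.
\begin{itemize}
\item Their algorithm depends only on order types, and it uses the lexicographic operation $\lex$ to remove all ties that are not forced. We retain from a fractional solution only the order of the probabilities of events. The result is a solution of a temporal CSP. We then remove its ties with $\lex$ in all possible ways, and averaging over these ways produces an exact fractional solution.
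\item They control a valued structure through the crisp relations of feasible and of optimal assignments. In the same spirit, we use optimal assignments to find one idempotent commutative operation that preserves feasibility. This operation suffices to repair a fractional solution while barely moving it, and so the costs need no separate treatment.
\end{itemize}

\subsection{Related work}
Fei~\cite{Fei} recently proved that CSPs of unbounded width require linearly many queries, and Yoshida~\cite{Y26} proved that CSPs of bounded width can be tested with sublinearly many. These results locate the boundary of sublinear testability, whereas we locate that of constant-query testability. Beyond width~1, robustness of BLP was known for templates with a finite integrality gap, such as the example in~\cite{DKM}. In the presence of equality and constants, a finite gap requires a near-unanimity polymorphism~\cite{DKM}. Example~\ref{ex:sign} has neither width~1 nor such a polymorphism.

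Barto and Kozik~\cite{BK} showed that the \emph{semidefinite} relaxation is robust for all CSPs of bounded width. This does not give constant-query testers, as $2$-colourability shows. We follow them in choosing a scale and a randomly shifted grid. Orderings of subsets are used for rounding in Brady's notes~\cite{Brady}, under the name \emph{vague elements}. Lemma~\ref{lem:inj} is a variant of these results, and we do not claim it as new. Brady and Mui~\cite[Appendix]{BM} conjectured a connection between weak consistency and BLP, and Lemma~\ref{lem:ties} establishes a connection of this kind. The last step of Lemma~\ref{lem:basis} is modelled on Eckmann's argument about spaces with a mean~\cite{Eck}. Our lower bound adapts Yoshida's construction~\cite{Y11} to costs.

\subsection{Outline}
Section~\ref{sec:prelim} fixes the terminology, and Section~\ref{sec:general} proves two lemmas that are needed throughout. Section~\ref{sec:crisp} treats CSPs, where we obtain a better bound than in general. Section~\ref{sec:valued} treats VCSPs and ends with the classification.

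\section{Preliminaries}\label{sec:prelim}

We write $[n]$ for $\{1,\dots,n\}$, $\pi_i$ for the $i$-th coordinate projection, and $\|\cdot\|$ for the $\ell_1$-norm. A \emph{set function} on a finite set $D$ is a map $g\colon 2^D\to\R$. Probability distributions and signed measures are regarded as set functions. The \emph{image} of $g$ under $\pi\colon D\to E$ is the set function $(\pi g)(S):=g(\pi^{-1}(S))$ on $E$.

\subsection{Valued constraint satisfaction problems}
A \emph{valued structure} $\bA$ consists of a finite set $A$ and finitely many cost functions
\[R\colon A^r\to(\Q\cap[0,1])\cup\{\infty\},\qquad r\ge1.\]
The restriction to $[0,1]$ is a normalisation. We write $\Feas(R)$ for the set of tuples of finite cost and $\Feas(\bA)$ for the structure with these relations. We assume that they are non-empty, since a tester can look for constraints with an empty relation by sampling. We call $\bA$ \emph{crisp} if all its finite costs are $0$, and then identify it with $\Feas(\bA)$.

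Throughout, $k$ is the largest arity in $\bA$ and $N:=|A|^k$. Constants hidden in asymptotic notation depend only on $\bA$, unless stated otherwise.

An \emph{instance} $\phi$ is a finite sum of \emph{constraints} $C=R(x_1,\dots,x_r)$. Variables and constraints may be repeated. The least cost of an assignment is denoted by $\opt(\phi)$. The problem $\VCSP(\bA)$ is to decide, given $\phi$ and $u\ge0$, whether $\opt(\phi)\le u$. For crisp $\bA$ this is the satisfiability problem $\CSP(\bA)$.

\subsection{Fractional polymorphisms}
A \emph{polymorphism} of a crisp structure is an operation that preserves its relations when applied componentwise. An operation is \emph{symmetric} if it is invariant under permuting its arguments, and \emph{idempotent} if it maps $(a,\dots,a)$ to $a$ for all $a$. An $\ell$-ary \emph{fractional polymorphism} of $\bA$ is a distribution $\omega$ on $\ell$-ary operations such that
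\[\mathbb E_{f\sim\omega}\,R(f(t^1,\dots,t^\ell))\le\frac1\ell\sum_{j=1}^\ell R(t^j)\]
for all cost functions $R$ and tuples $t^1,\dots,t^\ell$. It is \emph{symmetric} if all operations in its support are. Operations in the support are polymorphisms of $\Feas(\bA)$.

A \emph{fractional homomorphism} from $\bA$ to $\bB$ is a distribution on maps $f\colon A\to B$ with $\mathbb E\,R^{\bB}(f(t))\le R^{\bA}(t)$ for all $R$ and $t$.

\subsection{The basic linear programming relaxation}
A \emph{fractional assignment} $(p,\mu)$ for $\phi$ consists of a distribution $p_x$ on $A$ for each variable $x$ and a distribution $\mu_C$ on $\Feas(R)$ for each constraint $C=R(x_1,\dots,x_r)$. Its \emph{cost} and its \emph{defect} are, respectively,
\[\sum_C\mathbb E_{t\sim\mu_C}R(t)\qquad\text{and}\qquad\sum_C\sum_{i=1}^r\|\pi_i\mu_C-p_{x_i}\|.\]
Let $\blp(\phi)$ be the least cost of a fractional assignment of defect $0$, or $\infty$ if there is none. We say that BLP is \emph{exact} for $\bA$ if $\blp(\phi)=\opt(\phi)$ for all $\phi$.

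\begin{theorem}[\cite{KTZ}]\label{thm:ktz}
BLP is exact for $\bA$ if and only if $\bA$ has symmetric fractional polymorphisms of all arities.
\end{theorem}

\begin{definition}\label{def:robust}
BLP is \emph{robust} for $\bA$ if for every $\delta>0$ there is an $\eps>0$ with the following property. If an instance with at most $m$ constraints has a fractional assignment of cost at most $u$ and defect at most $\eps m$, then deleting at most $\delta m$ constraints yields an instance with optimum at most $u+\delta m$.
\end{definition}

For CSPs one usually requires exact marginals and lets the $\mu_C$ have average mass $\eps$ outside their relations. Moving this mass into the relations gives defect at most $2k\eps m$, so Definition~\ref{def:robust} implies the usual notion.

\subsection{Testing}
An instance has \emph{degree at most $d$} if each variable has at most $d$ occurrences. A tester is given $u$ and the set of $n$ variables. A \emph{query} $(x,j)$, where $j\in[d]$, returns the constraint and the position of the $j$-th occurrence of $x$, if it exists. The pair $(\phi,u)$ is \emph{$\eps$-far} if more than $\eps dn$ constraints must be deleted to make the optimum at most $u$. A \emph{$(d,\eps)$-tester} is a randomised algorithm for instances of degree at most $d$. It accepts with probability at least $2/3$ if $\opt(\phi)\le u$, and rejects with probability at least $2/3$ if $(\phi,u)$ is $\eps$-far.

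\section{General facts}\label{sec:general}

Call $\bA$ \emph{reduced} if BLP is exact for $\bA$ and $\Feas(\bA)$ has idempotent symmetric polymorphisms of all arities. Our first lemma is the usual passage to a core (compare~\cite{KO}), in the form that we need.

\begin{lemma}\label{lem:core}
If BLP is exact for $\bA$, then $\bA$ has a fractional homomorphism to a reduced substructure.
\end{lemma}

\begin{proof}
Let $\bB$ be a smallest substructure to which $\bA$ has a fractional homomorphism. By Theorem~\ref{thm:ktz} and composition, $\bB$ has symmetric fractional polymorphisms of all arities, so BLP is exact for $\bB$.

Let $e$ lie in the support of a unary fractional polymorphism of $\bB$. We claim that $e$ is a permutation. Note that $e$ maps optimal assignments of finite cost to optimal assignments. Consider the instance with variable set $B$ that contains $R(t)$ with multiplicity $w_{R,t}>0$ for each $R$ and each $t\in\Feas(R^{\bB})$. It has an optimal assignment with values in $e(B)$. Hence some feasibility-preserving map $f\colon B\to e(B)$ satisfies
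\[\sum_{R,t}w_{R,t}\,\bigl(R(f(t))-R(t)\bigr)\le0.\]
By scaling and continuity, such a map exists for all real weights $w\ge0$. The minimax theorem then gives a fractional homomorphism from $\bB$ to its substructure on $e(B)$. Thus $e(B)=B$ by minimality.

Now take $f$ in the support of a symmetric fractional polymorphism of $\bB$. By the claim, $e(x):=f(x,\dots,x)$ is a permutation. Since $e^{-1}$ is a power of $e$, the operation $e^{-1}\circ f$ is an idempotent symmetric polymorphism of $\Feas(\bB)$.
\end{proof}

Applying a fractional homomorphism to a fractional assignment increases neither its cost nor its defect. It therefore suffices to prove bounds on robustness for reduced structures.

The second lemma turns approximate agreement of marginals into exact agreement, at the price of losing additivity.

\begin{lemma}\label{lem:grid}
Let $(p,\mu)$ be a fractional assignment of defect $D$, let $1/h$ be a positive integer, and let $H_C\subseteq\Feas(R)$ be given for each constraint $C=R(x_1,\dots,x_r)$. There is a non-decreasing map $\rho\colon\R\to h\mathbb Z$ with
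\[\rho(0)=0,\qquad\rho(t+h)=\rho(t)+h,\qquad|\rho(t)-t|\le h,\]
such that all but at most $\frac{2^{|A|}}h\bigl(D+k\sum_C(1-\mu_C(H_C))\bigr)$ constraints satisfy
\begin{equation}\label{eq:agree}
\rho\bigl(p_{x_i}(S)\bigr)=\rho\bigl(\mu_C(\pi_i^{-1}(S)\cap H_C)\bigr)\qquad\text{for all }i\in[r]\text{ and }S\subseteq A.
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho(t):=h\lfloor t/h+\vartheta\rfloor$ with $\vartheta$ uniform in $[0,1)$. Then $\rho(t)\ne\rho(t')$ with probability at most $|t-t'|/h$. The two arguments of $\rho$ in~\eqref{eq:agree} differ by at most $\|\pi_i\mu_C-p_{x_i}\|+1-\mu_C(H_C)$. Summing over $C$, $i$, and $S$ gives the bound in expectation.
\end{proof}

Taking $S=A$ in~\eqref{eq:agree} gives $\rho(\mu_C(H_C))=1$. In particular, $H_C\neq\emptyset$ for these constraints.

\section{Crisp templates}\label{sec:crisp}

For CSPs we can do without additivity, because the order of the values in~\eqref{eq:agree} carries enough information.

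\begin{definition}
A set function $g\colon2^D\to\Q$ is a \emph{rank function} with \emph{support} $B\ne\emptyset$ if, for all $S\subseteq D$ and $a\in D\setminus S$,
\[g(S\cup\{a\})>g(S)\ \text{ if }a\in B,\qquad g(S\cup\{a\})=g(S)\ \text{ if }a\notin B.\]
An \emph{ordinal solution} of an instance consists of a rank function $g_x$ on $A$ for each variable $x$ and a rank function $g_C$ on $R$ for each constraint $C=R(x_1,\dots,x_r)$, such that $\pi_ig_C=g_{x_i}$ for all $i$. It is \emph{injective} if each of these functions is injective on the subsets of its support.
\end{definition}

These conditions involve only comparisons of rational numbers, so the existence of an ordinal solution is an instance of a temporal CSP. We refer to variables and constraints as \emph{nodes} and write $B_v$ for the support of $g_v$. Note that $\pi_i(B_C)=B_{x_i}$.

We need one result on local consistency. A \emph{binary instance} over a finite algebra $\mathbf A$ is a finite multigraph with the following labels. Each vertex $v$ carries a non-empty subuniverse $D_v$ of a finite power of $\mathbf A$. Each edge $vw$ carries a subuniverse of $D_v\times D_w$ that projects onto both factors. A \emph{solution} picks an element of each $D_v$ so that all edge relations hold. For a walk $P$ starting at $v$ and $S\subseteq D_v$, let $S+P$ be the image of $S$ under the composition of the relations along $P$. Concatenation of walks is also written additively.

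\begin{theorem}[Kozik~\cite{Kozik}; see also~\cite{Brady}]\label{thm:kozik}
Let $\mathbf A$ be a finite idempotent algebra that generates a congruence meet-semidistributive variety. A binary instance over $\mathbf A$ has a solution if, for every vertex $v$, every $a\in D_v$, and all closed walks $P,Q$ at $v$, there is a $j\ge0$ with $a\in\{a\}+j(P+Q)+P$.
\end{theorem}

The hypothesis on $\mathbf A$ holds if it has weak near-unanimity term operations of all arities at least three~\cite{MM}. In particular, it holds for the algebra of idempotent polymorphisms of a reduced crisp structure.

\begin{lemma}\label{lem:inj}
Let $\bA$ be crisp and reduced. Every instance with an injective ordinal solution is satisfiable.
\end{lemma}

\begin{proof}
Form a multigraph on the nodes by joining each constraint $C=R(x_1,\dots,x_r)$ to each $x_i$ with the relation $\{(t,t_i):t\in B_C\}$. A step from $x_i$ to $C$ sends $S$ to $\pi_i^{-1}(S)\cap B_C$, which has the same rank. A step from $C$ to $x_i$ sends $T$ to $\pi_i(T)$, whose rank is $g_C(\pi_i^{-1}(\pi_i(T)))\ge g_C(T)$. So ranks never decrease along walks.

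Let $P,Q$ be closed walks at $v$ and let $a\in B_v$. The sets
\[\{a\},\quad\{a\}+P,\quad\{a\}+P+Q,\quad\{a\}+P+Q+P,\quad\dots\]
have non-decreasing ranks. By injectivity they are eventually equal to a single set $S$. For all large $j$ we have $(S\cup\{a\})+j(P+Q)=S$. Thus $g_v(S\cup\{a\})\le g_v(S)$, which forces $a\in S$. We have shown that $a\in\{a\}+j(P+Q)+P$ for all large $j$.

Now replace each $B_v$ by its closure $D_v$ under the idempotent polymorphisms, and each edge relation by $\{(t,t_i):t\in D_C\}$. Then $D_C\subseteq R$ and $\pi_i(D_C)=D_{x_i}$. Any $a\in D_v$ has the form $f(a_1,\dots,a_\ell)$ with $a_1,\dots,a_\ell\in B_v$ and $f$ an idempotent polymorphism. Choose $j$ large enough for all $a_i$, and apply $f$ to the sequences of elements that lead from $a_i$ to $a_i$ along $j(P+Q)+P$. This gives $a\in\{a\}+j(P+Q)+P$. Theorem~\ref{thm:kozik} provides a solution, and its values on the variables satisfy the instance.
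\end{proof}

Next we remove the assumption of injectivity. It may be impossible to break the ties consistently within the given instance, so we make one copy of each node for every way of breaking them. Let $\lex\colon\Q^2\to\Q$ be an embedding of the lexicographic order into $(\Q;<)$.

\begin{lemma}\label{lem:ties}
Let $\bA$ be crisp and reduced. Every instance with an ordinal solution is satisfiable.
\end{lemma}

\begin{proof}
For each node $v$, let $\mathcal L_v$ be the set of injective maps from $2^{B_v}$ to $[2^N]$. For $C=R(x_1,\dots,x_r)$ and $\lambda\in\mathcal L_C$, define
\[\lambda^i(S):=\lambda(\pi_i^{-1}(S)\cap B_C)\qquad(S\subseteq B_{x_i}).\]
Distinct sets $S$ have distinct preimages, because $\pi_i(B_C)=B_{x_i}$. Hence $\lambda^i\in\mathcal L_{x_i}$, and $\lambda^i$ is uniformly distributed whenever $\lambda$ is.

Consider the instance with variables $(x,\lambda)$ for $\lambda\in\mathcal L_x$ and constraints
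\[(C,\lambda):=R\bigl((x_1,\lambda^1),\dots,(x_r,\lambda^r)\bigr)\qquad(\lambda\in\mathcal L_C).\]
Assign to the node $(v,\lambda)$ the set function $S\mapsto\lex(g_v(S),\lambda(S\cap B_v))$. This is a rank function with support $B_v$, and it is injective on $2^{B_v}$. By the definition of $\lambda^i$, these functions form an ordinal solution. Lemma~\ref{lem:inj} gives a satisfying assignment $f$ of the new instance.

Let $p_x$ be the distribution of $f(x,\lambda)$ for uniform $\lambda\in\mathcal L_x$. Let $\mu_C$ be the distribution of $(f(x_1,\lambda^1),\dots,f(x_r,\lambda^r))$ for uniform $\lambda\in\mathcal L_C$. Then $(p,\mu)$ is a fractional assignment of defect $0$ for the original instance. Since BLP is exact, that instance is satisfiable.
\end{proof}

\begin{theorem}\label{thm:crisp}
Let $\bA$ be crisp with symmetric polymorphisms of all arities, and let $J\ge1$ be an integer. If an instance with at most $m$ constraints has a fractional assignment of defect at most $2^{-J}m$, then it can be made satisfiable by deleting $O(m/J)$ constraints.
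\end{theorem}

\begin{proof}
By Lemma~\ref{lem:core} we may assume that $\bA$ is reduced. For $j\in[J]$, let $H_C^j:=\{t:\mu_C(t)\ge2^{-j}\}$. Summing a geometric series for each tuple gives
\[\sum_{j=1}^J2^j\bigl(1-\mu_C(H_C^j)\bigr)\le2N.\]
Apply Lemma~\ref{lem:grid} with $h=2^{-j}$ and $H_C=H_C^j$. The resulting bounds, summed over $j$, are at most $2^{|A|+1}(1+kN)m$. So for some $j$ only $O(m/J)$ constraints violate~\eqref{eq:agree}. Delete them, and ignore the variables that no longer occur.

Put $g_x(S):=\rho(p_x(S))$ and $g_C(T):=\rho(\mu_C(T\cap H_C))$. Each element of $H_C$ has mass at least $h$, so $g_C$ is a rank function with support $H_C$. By~\eqref{eq:agree}, $\pi_ig_C=g_{x_i}$, and images of rank functions are rank functions. We thus have an ordinal solution, and Lemma~\ref{lem:ties} applies.
\end{proof}

In other words, defect $\eps m$ leads to $O(m/\log(1/\eps))$ violated constraints. This order is optimal already for Horn satisfiability~\cite{GZ}.

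\begin{example}\label{ex:sign}
We add a dual Horn clause to a variant of the example in~\cite{KS}. Let $A=\{-1,0,1\}$ carry all singleton relations and
\[R=\{(a,b,c):a+b+c\ge1\},\quad E=\{(a,-a):a\in A\},\quad H=\{(a,b,c)\in\{0,1\}^3:c\le a+b\}.\]
The operations $\sgn(x_1+\dots+x_\ell)$ are polymorphisms, so Theorem~\ref{thm:crisp} applies. The template does not have width~1: the instance $R(x,x,x)+E(x,x)$ is unsatisfiable, although all unary projections of $R$ and $E$ equal $A$. The relation $H$ excludes near-unanimity polymorphisms.
\end{example}

\section{Valued templates}\label{sec:valued}

The fractional assignment found in Lemma~\ref{lem:ties} may be far from the one we started with, so its cost is not under control. We now restore additivity in a different way, by a linear map that commutes with taking marginals.

\subsection{Functions on quotient algebras}
In this subsection, an \emph{algebra} is a finite non-empty set with an idempotent commutative binary operation $\cdot$, which need not be associative. For a congruence $\theta$ of an algebra $\mathbf B$, let $V(\theta)\subseteq\R^B$ be the space of functions that are constant on the classes of $\theta$. Note that $V(\theta)\cap V(\eta)=V(\theta\vee\eta)$.

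The following lemma says that these spaces generate a distributive lattice. For arbitrary equivalence relations this fails already on a three-element set. The idea of the proof is that the map $x\mapsto x\cdot y$ would act on any obstruction as multiplication by $1/2$, which a map on a finite set cannot do.

\begin{lemma}\label{lem:basis}
Let $\theta_1,\dots,\theta_n$ be congruences of an algebra $\mathbf B$. Then $\R^B$ has a basis that contains a basis of each $V_i:=V(\theta_i)$.
\end{lemma}

\begin{proof}
We use induction on $n$, for all algebras at once. The statement holds for any two subspaces, so let $n\ge3$. The classes of $\theta_1\vee\dots\vee\theta_n$ are subalgebras by idempotence, and each $V_i$ is the direct sum of its restrictions to these classes. We may therefore assume that there is only one class.

For $\emptyset\ne I\subseteq[n]$, let $V_I:=\bigcap_{i\in I}V_i$, and choose a complement $W_I$ of $\sum_{j\notin I}V_{I\cup\{j\}}$ in $V_I$. Then $V_I=\sum_{J\supseteq I}W_J$, and $W_{[n]}$ consists of the constant functions. Let $\tV$ be the external direct sum of the $W_I$, let $q\colon\tV\to\R^B$ be the summation map, and let $F:=\ker q$. It suffices to prove $F=0$, because then the union of bases of the $W_I$ extends to the required basis.

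\smallskip\noindent\emph{Step 1: for each $i$, the projection $F\to W_{\{i\}}$ is injective.}
Suppose that $(w_I)_I\in F$ is non-zero and $w_{\{i\}}=0$. Let $I$ be inclusion-minimal with $w_I\ne0$.

If $|I|\ge2$, then $w_I\in V_I\cap\sum_{j\notin I}V_j$. This expression involves at most $n-1$ congruences. By induction their spaces have a common basis, so the intersection equals $\sum_{j\notin I}V_{I\cup\{j\}}$. This contradicts the choice of $W_I$.

If $I=\{l\}$, then $l\ne i$, and the same reasoning gives
\[w_{\{l\}}+w_{\{i,l\}}\in V_l\cap\sum_{j\notin\{i,l\}}V_j=\sum_{j\notin\{i,l\}}V_{\{l,j\}}.\]
Hence $w_{\{l\}}\in\sum_{j\ne l}V_{\{l,j\}}$, which is again a contradiction.

\smallskip\noindent\emph{Step 2: lifting the operation.}
By Step~1, $q$ restricts to an isomorphism from $\tV_I:=\bigoplus_{J\supseteq I}W_J$ onto $V_I$. Identify $\R^B\otimes\R^B$ with $\R^{B\times B}$. For $y\in B$, consider the linear maps
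\[(\tau_yf)(x):=f(x\cdot y),\qquad(\Delta f)(x,x'):=f(x\cdot x'),\qquad(\nabla G)(x):=G(x,x).\]
They send $V_I$ to $V_I$, $V_I$ to $V_I\otimes V_I$, and $V_I\otimes V_I$ to $V_I$, respectively. Put
\[T:=\bigoplus_{I\cap J\ne\emptyset}W_I\otimes W_J\ \subseteq\ \tV\otimes\tV.\]
We lift the three maps to $\tilde\tau_y\colon\tV\to\tV$, $\tilde\Delta\colon\tV\to T$, and $\tilde\nabla\colon T\to\tV$. On the summand $W_I$ we use the isomorphism $\tV_I\cong V_I$, and on $W_I\otimes W_J$ we use $\tV_{I\cap J}\cong V_{I\cap J}$.

All these isomorphisms are restrictions of $q$. So on each $\tV_I$, and on each $\tV_I\otimes\tV_I$, the lifts correspond to the original maps. As the spaces $\tV_I$ span $\tV$, we obtain the following, where $q_y(\alpha):=q(\alpha)(y)$.
\begin{enumerate}
\item[(a)] The tensor $\tilde\Delta\alpha$ is symmetric, and $\tilde\nabla\tilde\Delta\alpha=\alpha$, by commutativity and idempotence.
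\item[(b)] $(\id\otimes q_y)\tilde\Delta=\tilde\tau_y$ and $q\tilde\tau_y=\tau_yq$. In particular, $\tilde\tau_y(F)\subseteq F$.
\item[(c)] $\tilde\nabla(\beta\otimes1)=\tilde\nabla(1\otimes\beta)=\beta$, where $1\in W_{[n]}$ is the constant function.
\item[(d)] For each $y$ there are $a<b$ with $\tilde\tau_y^{\,a}=\tilde\tau_y^{\,b}$, because $B$ is finite.
\end{enumerate}

\noindent\emph{Step 3: $\tilde\tau_y$ acts on $F$ as multiplication by $1/2$.}
Let $\alpha\in F$. A summand $W_{\{i\}}\otimes W_J$ occurs in $T$ only if $i\in J$. By~(b), the $\{i\}$-component of $\tilde\tau_y\alpha$ therefore depends only on the $\theta_i$-class of $y$. By Step~1, the same is true of $\tilde\tau_y\alpha$ itself. The join of the $\theta_i$ has one class, so $\beta:=\tilde\tau_y\alpha\in F$ does not depend on $y$.

Consider the symmetric tensor
\[z:=\tilde\Delta\alpha-\beta\otimes1-1\otimes\beta\in T.\]
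We have $(\id\otimes q_y)z=\beta-\beta-0=0$ for all $y$, so $z\in\tV\otimes F$. By symmetry, $z\in F\otimes F$. The projection $F\otimes F\to W_{\{1\}}\otimes W_{\{2\}}$ is injective by Step~1, and it sends $z$ to $0$ because $z\in T$. Thus $z=0$. Applying $\tilde\nabla$ and using (a) and (c) gives $\alpha=2\beta$.

Finally, (d) yields $2^{-a}\alpha=2^{-b}\alpha$ for every $\alpha\in F$, so $F=0$.
\end{proof}

\begin{proposition}\label{prop:add}
For every algebra $\mathbf B$ there is a linear map $P_{\mathbf B}$ from set functions on $B$ to signed measures on $B$, such that
\begin{enumerate}
\item $P_{\mathbf B}(g)=g$ if $g$ is a signed measure,
\item $P_{\mathbf B}(g)$ has total mass $g(B)$, and
\item $\pi P_{\mathbf B}(g)=P_{\mathbf B'}(\pi g)$ for every surjective homomorphism $\pi\colon\mathbf B\to\mathbf B'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $V(\theta)$ with $\R^{B/\theta}$, equipped with the standard inner product. Let $U(\theta)$ be the orthogonal complement of $\sum_{\eta>\theta}V(\eta)$ in $V(\theta)$. By downward induction, the spaces $U(\theta)$ span $\R^B$.

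Apply Lemma~\ref{lem:basis} to all congruences of $\mathbf B$. For each basis vector $v$ there is a largest congruence $\theta_v$ with $v\in V(\theta_v)$, and $\dim U(\theta)$ is the number of $v$ with $\theta_v=\theta$. These dimensions add up to $|B|$. So every $f\in\R^B$ is uniquely of the form $\sum_\theta f_\theta$ with $f_\theta\in U(\theta)$. Define $P_{\mathbf B}(g)$ by
\[\int f\,dP_{\mathbf B}(g):=\sum_\theta\ \sum_{c\in B/\theta}f_\theta(c)\,g(c).\]
If $g$ is a signed measure, the inner sum is $\int f_\theta\,dg$, which gives item~1. Item~2 follows by taking $f=1$.

For item~3, let $\theta'$ be a congruence of $\mathbf B'$ and let $\theta$ be its preimage. Then $\pi$ induces an isomorphism $\mathbf B/\theta\to\mathbf B'/\theta'$, so $f\mapsto f\circ\pi$ maps $U(\theta')$ onto $U(\theta)$. For $f\in\R^{B'}$, the decomposition of $f\circ\pi$ is therefore $\sum_{\theta'}f_{\theta'}\circ\pi$, and
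\[\int f\circ\pi\,dP_{\mathbf B}(g)=\sum_{\theta'}\ \sum_{c\in B'/\theta'}f_{\theta'}(c)\,g(\pi^{-1}(c))=\int f\,dP_{\mathbf B'}(\pi g).\qedhere\]
\end{proof}

\subsection{Robustness}
To use Proposition~\ref{prop:add}, we need each $\mu_C$ to be concentrated on a subalgebra. We also need every element of that subalgebra to have enough mass to stay non-negative after the correction. A small perturbation achieves both.

\begin{theorem}\label{thm:robust}
Suppose that BLP is exact for $\bA$. There is a constant $c$ such that the following holds for all sufficiently large integers $J$. If an instance with at most $m$ constraints has a fractional assignment of cost at most $u$ and defect at most $J^{-c^J}m$, then deleting $O(m/J)$ constraints yields an instance with optimum at most $u+2m/J$. In particular, BLP is robust for $\bA$.
\end{theorem}

\begin{proof}
We may assume that $\bA$ is reduced. Fix an idempotent commutative polymorphism $\cdot$ of $\Feas(\bA)$ and put $\mathbf A:=(A;\cdot)$. Choose $K$ such that $\|P_{\mathbf B}(g)\|\le K\max_S|g(S)|$ for all subalgebras $\mathbf B$ of $\mathbf A,\dots,\mathbf A^k$ and all $g$.

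Let $w$ be the term given by the complete binary tree of depth $N$, with $M:=2^N$ distinct variables. For $X\subseteq A^r$ with $r\le k$, the set $w(X,\dots,X)$ is the subuniverse generated by $X$. Indeed, $X\subseteq X\cdot X$ by idempotence, and iterating $X\mapsto X\cdot X$ stabilises within $N$ steps. Put $c:=M+3$, let $J\ge\max(K,2)$, and put $\delta:=1/J$.

\smallskip\noindent\emph{Choosing a scale.}
Let $\eta_j:=J^{-c^j}$. The $J$ intervals $[\eta_{j+1},\eta_j)$ with $0\le j<J$ are disjoint. So for some $j$, at most $Nm/J$ constraints $C$ have a tuple whose mass under $\mu_C$ lies in $[\eta_{j+1},\eta_j)$. Delete these constraints and put $\eta:=\eta_j\le\delta$. The defect is at most $\eta^{M+3}m$. For each remaining constraint, let $X_C$ be the set of tuples of mass at least $\eta$, and let $H_C$ be the subuniverse that it generates. Then $1-\mu_C(X_C)\le N\eta^{M+3}$.

\smallskip\noindent\emph{Perturbing.}
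For a distribution $\nu$ on a power of $A$, let $\nu':=(1-\delta)\nu+\delta\,w(\nu)$. Here $w(\nu)$ is the distribution of $w$ applied to $M$ independent samples from $\nu$. The map $\nu\mapsto\nu'$ commutes with projections and multiplies distances by at most $M$. So $(p',\mu')$ is a fractional assignment of defect at most $M\eta^{M+3}m$ and cost at most $u+\delta m$. Moreover,
\begin{equation}\label{eq:mass}
\mu'_C(t)\ge\delta\eta^M\ \text{ for all }t\in H_C,\qquad1-\mu'_C(H_C)\le MN\eta^{M+3}.
\end{equation}

\noindent\emph{Rounding to a grid.}
Apply Lemma~\ref{lem:grid} to $(p',\mu')$ with $h:=\eta^{M+2}$. At most $2^{|A|}M(1+kN)\eta m=O(m/J)$ constraints violate~\eqref{eq:agree}. Delete them too, and ignore the variables that no longer occur. Put $B_x:=\{a:\rho(p'_x(a))>0\}$, and define
\[g_x(S):=\rho(p'_x(S))\quad(S\subseteq B_x),\qquad g_C(T):=\rho(\mu'_C(T))\quad(T\subseteq H_C).\]
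Since $\delta\eta^M\ge h$, equation~\eqref{eq:agree} for singletons and~\eqref{eq:mass} show that $\pi_i(H_C)=B_{x_i}$. So each $B_x$ is a subuniverse, and $\pi_i\colon\mathbf H_C\to\mathbf B_{x_i}$ is a surjective homomorphism. Equation~\eqref{eq:agree} also gives $\pi_ig_C=g_{x_i}$ and $g_C(H_C)=1$.

\smallskip\noindent\emph{Restoring additivity.}
Put $p^*_x:=P_{\mathbf B_x}(g_x)$ and $\mu^*_C:=P_{\mathbf H_C}(g_C)$. By Proposition~\ref{prop:add}, these signed measures have total mass $1$ and satisfy $\pi_i\mu^*_C=p^*_{x_i}$. If $\nu_C$ denotes the restriction of $\mu'_C$ to $H_C$, then
\[\|\mu^*_C-\nu_C\|=\|P_{\mathbf H_C}(g_C-\nu_C)\|\le Kh\le\delta\eta^M.\]
By~\eqref{eq:mass}, $\mu^*_C$ is non-negative, and hence so are its marginals. Thus $(p^*,\mu^*)$ is a fractional assignment of defect $0$ for the remaining instance, and its cost is at most $u+2\delta m$. The statement follows because BLP is exact.
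\end{proof}

\subsection{A constant-query tester}
Robustness leads to a tester because BLP can be approximated by a local computation, whose result can be estimated by sampling~\cite{PR,Y11}. Since we allow finite and infinite costs together, we give a direct argument.

\begin{lemma}\label{lem:tester}
If BLP is exact for $\bA$, then for all $d$ and $\eps>0$ there is a $(d,\eps)$-tester whose number of queries is independent of $n$. For fixed $d$, this number is at most triply exponential in $O(1/\eps)$, and at most doubly exponential if $\bA$ is crisp.
\end{lemma}

\begin{proof}
Put $m:=dn$, which bounds both the number of constraints and the number of occurrences of variables. We may assume that $u\le m$. Let $J=\Theta(1/\eps)$ be sufficiently large. If $m<J$, we read the whole instance. Otherwise, put $\xi:=J^{-c^J}$ with $c$ from Theorem~\ref{thm:robust}, or $\xi:=2^{-J}$ if $\bA$ is crisp, and let $\Lambda:=4|A|/\xi^2$. For a fractional assignment $z=(p,\mu)$, define
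\[\Psi(z):=\operatorname{cost}(z)+\Lambda\sum_C\sum_i\|\pi_i\mu_C-p_{x_i}\|_2^2.\]
This is a convex function on a product of simplices of squared Euclidean diameter at most $4m$. Its gradient is $L$-Lipschitz for some $L=O(\Lambda d)$ that does not depend on the instance.

Start from the uniform distributions and run $T:=\lceil2LJ\rceil$ steps of projected gradient descent with step size $1/L$. By~\cite[Theorem~3.1]{BT}, the error after $T$ steps is at most $L/(2T)$ times the squared diameter. So the resulting point $z$ satisfies $\Psi(z)\le\min\Psi+m/J$.

In each step, the distribution at a variable or constraint is updated using only its own value and the values at the incident constraints or variables. Hence the contribution of one constraint to $\Psi(z)$ can be computed with $(2kd)^{O(T)}$ queries. This contribution lies in $[0,1+2k\Lambda]$. We sample pairs $(x,j)$ uniformly, counting a constraint when the sampled occurrence is in its first position. With $O(\Lambda^2J^2)$ samples we estimate $\Psi(z)$ to within $m/J$ with probability at least $2/3$. We accept if the estimate is at most $u+2m/J$.

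Suppose that the estimate is accurate. If $\opt(\phi)\le u$, then $\min\Psi\le u$ and we accept. Conversely, if we accept, then $\Psi(z)\le u+3m/J\le4m$. By the Cauchy--Schwarz inequality, the defect of $z$ is at most $\sqrt{|A|m\cdot4m/\Lambda}=\xi m$. By Theorem~\ref{thm:robust} or Theorem~\ref{thm:crisp}, after deleting $O(m/J)$ constraints there is an assignment of cost at most $u+5m/J$. Positive costs in $\bA$ are bounded below by a constant, so deleting $O(m/J)$ more constraints makes the cost at most $u$. By the choice of $J$, the pair $(\phi,u)$ is not $\eps$-far.
\end{proof}

\subsection{A lower bound}
Following~\cite{Y11}, we compare a random instance with one in which a fractional assignment has been planted.

\begin{lemma}\label{lem:lower}
If BLP is not exact for $\bA$, then there are $d$ and $\eps>0$ such that every $(d,\eps)$-tester makes $\Omega(\sqrt n)$ queries.
\end{lemma}

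\begin{proof}
Fix an instance $\phi_0$ with variable set $X$ and $b:=\blp(\phi_0)<\opt(\phi_0)$. For a family $q=(q_x)_{x\in X}$ of distributions on $A$ and $\Lambda\ge1$, put
\[\Phi_\Lambda(q):=\sum_{C=R(x_1,\dots,x_r)}\mathbb E\,\min\{R(a_1,\dots,a_r),\Lambda\},\]
where the $a_i\sim q_{x_i}$ are independent.

We claim that $\Phi_\Lambda\ge b+2\gamma$ everywhere, for some $\Lambda$ and some $\gamma>0$. Otherwise, by compactness, some $q$ satisfies $\Phi_\Lambda(q)\le b$ for all $\Lambda$. Then $q$ and the product distributions form a fractional assignment $z$ of defect $0$ and cost $b$. Choose a value in the support of each $q_x$, and view this assignment as a fractional assignment $z_0$. Its cost exceeds $b$, and its support lies within that of $z$. For small $t>0$, the point $z+t(z-z_0)$ is then a fractional assignment of defect $0$ and cost less than $b$, a contradiction.

\smallskip\noindent\emph{The two distributions.}
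Let $(p,\mu)$ be a rational fractional assignment of defect $0$ and cost $b$. Let $T$ be a large constant and let $s$ be a multiple of all denominators. Our instances have the variables $X\times[s]$, padded with $O(1)$ isolated variables to reach a given $n$. For each constraint $C=R(x_1,\dots,x_r)$ of $\phi_0$ and each $j\in[T]$, we choose permutations $\sigma_1,\dots,\sigma_r$ of $[s]$ and add the constraints
\[(C,j,l):=R\bigl((x_1,\sigma_1(l)),\dots,(x_r,\sigma_r(l))\bigr)\qquad(l\in[s]).\]
The degree is bounded by some $d=O(T)$. The threshold is $u:=Tsb$.

In the distribution $\mathcal N$, all permutations are uniform and independent. By the claim, a fixed assignment has expected cost at least $Ts(b+2\gamma)$ when costs are truncated at $\Lambda$. A transposition in one permutation changes this cost by at most $2\Lambda$. By the bounded differences inequality for permutations~\cite{McD}, the truncated cost is below $Ts(b+\gamma)$ with probability $e^{-\Omega(Ts)}$. For large $T$ we can take a union bound over the $|A|^{|X|s}$ assignments. So with probability $1-o(1)$, at least $\gamma Ts/\Lambda$ constraints must be deleted to reach cost $u$. The instance is then $\eps$-far for a constant $\eps>0$.

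In the distribution $\mathcal Y$, we first label the variables in each $\{x\}\times[s]$ at random with values whose frequencies are exactly $p_x$. For each $C$ and $j$, we label the triples $(C,j,l)$ at random with tuples whose frequencies are exactly $\mu_C$. Each $\sigma_i$ is then uniform subject to the label of $(x_i,\sigma_i(l))$ being the $i$-th entry of the label of $(C,j,l)$. This is possible because the defect is $0$. The labels form an assignment of cost $u$.

\smallskip\noindent\emph{Indistinguishability.}
Allow the tester to evaluate the permutations and their inverses. One query is simulated by at most $k$ evaluations. Fix its random choices, and suppose that it makes $e\le\sqrt s$ evaluations, none with an answer that is already known. They reveal a graph with $e$ edges between triples and variables. Under $\mathcal N$, this graph is a forest with probability $1-O(e^2/s)$, and each transcript has probability at most $(s-e)^{-e}$.

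Fix a transcript that is a forest, and consider $\mathcal Y$. Labels are drawn without replacement. So a given consistent labelling of the at most $2e$ vertices of the forest has probability at least $1-O(e^2/s)$ times the product of the frequencies of its labels. Given the labels, the edges all occur with probability at least the product of the numbers $1/(s\,p_x(a))$, one for each edge, where $a$ is the label of its endpoint in $\{x\}\times[s]$.

Root each tree at a variable and sum over the consistent labellings, starting at the leaves. A root contributes $\sum_ap_x(a)=1$. A triple attached in position $i$ to a parent labelled $a$ contributes $\sum_{t:\,t_i=a}\mu_C(t)/(s\,p_{x_i}(a))=1/s$. A variable that is not a root has a forced label and also contributes $1/s$. So the transcript has probability at least $(1-O(e^2/s))s^{-e}$ under $\mathcal Y$. The two distributions of transcripts therefore have total variation distance $O(e^2/s)$, and a tester needs $e=\Omega(\sqrt s)$.
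\end{proof}

\subsection{Classification}
Putting the results together gives the dichotomy.

\begin{theorem}\label{thm:main}
Let $\bA$ be a valued structure with a finite domain and finitely many cost functions. Exactly one of the following holds.
\begin{enumerate}
\item $\bA$ has symmetric fractional polymorphisms of all arities. Then BLP is robust for $\bA$, and for all $d$ and $\eps>0$ the problem $\VCSP(\bA)$ has a $(d,\eps)$-tester whose number of queries is independent of $n$.
\item There are $d$ and $\eps>0$ such that every $(d,\eps)$-tester for $\VCSP(\bA)$ makes $\Omega(\sqrt n)$ queries.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:ktz}, the condition in item~1 holds if and only if BLP is exact. If it is exact, Theorem~\ref{thm:robust} and Lemma~\ref{lem:tester} give the conclusions of item~1, which exclude item~2. If it is not, Lemma~\ref{lem:lower} gives item~2.
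\end{proof}

For classical CSPs, the statement takes the following form.

\begin{corollary}
For a finite relational structure $\bA$, the following are equivalent.
\begin{enumerate}
\item $\bA$ has symmetric polymorphisms of all arities.
\item BLP is robust for $\bA$.
\item BLP is robust for $\bA$ with $\delta=O(1/\log(1/\eps))$.
\item $\CSP(\bA)$ is testable with constantly many queries, for all $d$ and $\eps$.
\item $\CSP(\bA)$ is testable with $o(\sqrt n)$ queries, for all $d$ and $\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
Items 1, 4, and 5 are equivalent by Theorem~\ref{thm:main}. Item~1 implies item~3 by Theorem~\ref{thm:crisp}, and item~3 implies item~2. Assume item~2, and apply it with $\delta<1/m$ to an instance with $m$ constraints and a fractional assignment of defect $0$. No constraint is deleted, so the instance is satisfiable. Thus BLP is exact, and item~1 follows from Theorem~\ref{thm:ktz}.
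\end{proof}

\section{Future work}
We have determined when constantly many queries suffice, but not how this constant must depend on $\eps$. One source of loss is the perturbation in Theorem~\ref{thm:robust}, which gives only $\delta=O(1/\log\log(1/\eps))$.

\begin{question}
Does the bound $\delta=O(1/\log(1/\eps))$ hold for every valued structure for which BLP is exact? For fixed $d$, can every such problem be tested with $2^{\operatorname{poly}(1/\eps)}$ queries?
\end{question}

\end{document}
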